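# Cutting pseudo-parabolas with $n^{4/3+\varepsilon}$ cuts, and the Szemerédi–Trotter bound for circles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $n$ pseudo-parabolas can be cut into $O(n^{4/3+\varepsilon})$ pseudo-segments. This determines the exponent in the problem of Tamaki and Tokuyama; the previous upper bound was $O(n^{3/2})$. It follows that $n$ circles have $O(n^{4/3+\varepsilon})$ points of tangency, which determines the exponent in Wolff's tangency problem. It also follows that $n$ points and $n$ arbitrary circles have $O(n^{4/3+\varepsilon})$ incidences.

## 1. Introduction

Iosevich, Jorati and Łaba [IJL, Corollary 3.3] used Fourier analysis to prove that

$$\#\{(a,a')\in A\times A:\ |a-a'|=r(a)\}=O_\varepsilon(|A|^{4/3+\varepsilon})$$

when $A\subset[0,1]^2$ is homogeneous and $r$ is smooth with $|\nabla r|\le c<1$. We prove this bound for every finite planar set and every positive function $r$. It is a consequence of a purely topological theorem.

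A family of *pseudo-parabolas* is a finite family of graphs of continuous functions $\mathbb R\to\mathbb R$ such that any two meet at most twice and, if they meet twice, cross at both points. A pair that meets twice forms a *lens*, consisting of the two closed arcs between the crossings. Two lenses *overlap* if they have intersecting arcs on the same curve. Arcs are *pseudo-segments* if any two meet at most once.

**Theorem 1.** For every $\varepsilon>0$, any $n$ pseudo-parabolas have $O_\varepsilon(n^{4/3+\varepsilon})$ pairwise non-overlapping lenses, and can be cut into $O_\varepsilon(n^{4/3+\varepsilon})$ pseudo-segments.

**Theorem 2.** Any $n$ circles in the plane can be cut into $O_\varepsilon(n^{4/3+\varepsilon})$ pseudo-segments. There are $O_\varepsilon(n^{4/3+\varepsilon})$ points at which two of them are tangent.

**Theorem 3.** The number of incidences between $m$ points and $n$ circles in the plane, or $n$ parabolas $y=ax^2+bx+c$, is

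$$O_\varepsilon\big(m^{2/3}n^{2/3}+m^{1/2}n^{5/6+\varepsilon}+m+n\big).$$

For $n$ pseudo-parabolas it is $O_\varepsilon(m^{2/3}n^{2/3}+m+n^{4/3+\varepsilon})$.

### Previous results and sharpness

*Cutting.* Tamaki and Tokuyama [TT] proved the bounds $O(n^{5/3})$ and $\Omega(n^{4/3})$ for pseudo-parabolas. The upper bound was improved to $O(n^{8/5})$ by Agarwal et al. [A+], to $O(n^{3/2}\log n)$ by Marcus and Tardos [MT], and to $O(n^{3/2})$ by Janzer, Janzer, Methuku and Tardos [JJMT]. The bound $O(n+\sqrt{nX})$ for families with $X$ crossings appears in [P1].

The very recent preprint [P2] addresses the $3/2$ barrier for genuine circles and parabolas. I have not had access to its full text and do not quote its exponent. Theorem 1 has the optimal exponent and needs no algebraic hypothesis.

*Tangencies.* The problem is due to Wolff [W]. Ellenberg, Solymosi and Zahl [ESZ] proved $O(n^{3/2})$. Maldague and Ortiz [MO] proved $O(n^{25/18+\varepsilon})$ for well-spaced circles. A lattice example gives $\Omega(n^{4/3})$, the conjectured order; see [MO].

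*Incidences.* The bound for circles developed in [AS, A+, MT, JJMT] is $O(m^{2/3}n^{2/3}+m^{6/11}n^{9/11}+m+n)$, which is $O(n^{15/11})$ when $m=n$.

Szemerédi–Trotter configurations show that the first term in Theorem 3 is necessary. For parabolas the second term is also necessary, up to $n^\varepsilon$. To see this, take the grid $[k]\times[3k^2\ell]$ and positive integer coefficients $a\le\ell$, $b\le k\ell$, $c\le k^2\ell$. There are $k^4\ell^3\asymp m^{1/2}n^{5/6}$ incidences. We do not claim that the second term is sharp for circles, and we do not treat general closed pseudo-circles.

### Idea of the proof

We show that any exponent larger than $4/3$ improves itself. A cutting bound makes short arcs behave almost like pseudo-lines. Such arcs admit an efficient two-dimensional partition (Lemma 10), which in turn shortens the arcs they form lenses with. Iterating this reproduces the assumed exponent exactly. Two further partitions (Lemmas 8 and 9) give a strict gain.

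We use the following classical facts.

* **Random sampling** [CS]. Given $n$ pseudo-parabolas and $1\le r\le n$, there are $O(r)$ of them whose vertical decomposition has $O(r^2)$ open cells, each meeting $O((n/r)\log n)$ of the curves.
* **Envelopes.** The upper envelope of $n$ pseudo-parabolas has at most $2n-1$ pieces.
* **Van Kampen's obstruction** ([vK]; see [M2]). Let $\mathsf K$ be the complete graph on five vertices. Let $\widetilde{\mathsf K}$ be the union of the products $\sigma\times\tau$ over ordered pairs of disjoint edges. There is no continuous $F:\widetilde{\mathsf K}\to S^1$ with $F(v,u)=-F(u,v)$.
* **Mixing** [SJ]. Consider the lazy random walk on a connected graph with at most $N$ edges, conductance $\phi$ and stationary measure $\pi$. After $O(\phi^{-2}\log N)$ steps it is at each vertex $v$ with probability at least $\pi(v)/2$.

## 2. From packing to cutting

Let $\nu(n)$ be the maximum number of non-overlapping lenses among $n$ pseudo-parabolas. A *cut* is a point on a specified curve. It cuts the lenses whose arc on that curve contains it. The next lemma uses the sampling argument of [CS, TT].

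**Lemma 4.** Let $0<\sigma\le1$ and suppose $\nu(m)\le Am^{1+\sigma}$ for all $m\le n$. For any $n$ pseudo-parabolas and $0<w\le n$, there are $O_\sigma(An(n/w)^\sigma)$ cuts that leave $O(Anw(n/w)^\sigma)$ lenses uncut. If $w<1$, no lens is left uncut.

*Proof.* Suppose each point of each curve lies on at most $D$ uncut lenses of that curve, where $1\le D\le n$. Let $X$ be the number of uncut lenses.

Sample each curve with probability $1/(4D)$. Retain an uncut lens if both its curves are sampled and no other sampled uncut lens contains its left endpoint on a shared curve. This excludes at most $2D$ third curves, so it happens with probability at least $1/(32D^2)$. Retained lenses do not overlap. Taking expectations gives $X=O(AnD(n/D)^\sigma)$.

Now repeatedly cut at a point that cuts more than $D/2$ uncut lenses. This stops after at most $2X/D=O(An(n/D)^\sigma)$ cuts, and then $D$ can be halved. Start with $D=n$ and stop when $D\le w$ or $D<1$. ∎

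It therefore suffices to prove the first assertion of Theorem 1. Suppose it is false. By [MT], there is $\theta\in[1/2,1)$ such that

$$\limsup_{n\to\infty}\frac{\log\nu(n)}{\log n}=1+\frac1{1+2\theta}.$$

We work along a sequence of $n$ attaining this limit, passing to subsequences when needed. Put $N=\nu(n)$ and $k=N/n$. Then

$$N=k^{2+2\theta+o(1)}.\tag{1}$$

Write $X\lessapprox Y$ for $X\le N^{o(1)}Y$, uniformly over the objects concerned. The letter $\Lambda$ denotes a factor $N^{o(1)}$ chosen sufficiently large compared with those already present. The argument has a bounded number of steps, so these losses stay $N^{o(1)}$.

Lemma 4 with $w=mK^{-1-2\theta}$ gives the following.

**(H)** For any $m=O(N)$ pseudo-parabolas and any $K\ge1$, there are $\lessapprox mK$ cuts that leave $\lessapprox m^2K^{-2\theta}$ lenses uncut.

## 3. Systems and groupings

### Normalization

Choose a breakpoint in each gap between abscissae of meeting points, including the two unbounded gaps. Replace each curve by its linear interpolation at these breakpoints. Append one more linear piece that restores the initial vertical order, and extend by constants. Non-overlapping lenses remain non-overlapping lenses.

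Now any two curves are disjoint or cross twice, and they have the same order at both ends. Identify $\mathbb T=\mathbb R\cup\{\infty\}$ with a round circle.

**(A)** For any two curves $f,g$, the set $\{f>g\}$ is an arc of $\mathbb T$, possibly empty or all of $\mathbb T$. In particular, $f-g$ cannot alternate in sign at four cyclically ordered points.

When we need several copies of a curve, we use very small distinct vertical translates.

### Systems

A *system* is a bipartite graph $(P,Q,E)$ whose vertices form such a family of curves, with the following properties.

* Each edge $e=pq$, with $p\in P$ and $q\in Q$, is a lens over a compact interval $J_e$, and $p>q$ in the interior of $J_e$.
* Edges at a common vertex have disjoint intervals.
* Each edge has a *witness* $x_e$ in the interior of $J_e$. The witnesses are distinct, and no two curves cross above a witness.

We order edges by their witnesses. If $e=pq$ and $e'=p'q$ are distinct edges, then

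$$p(x_e)>q(x_e)>p'(x_e).\tag{2}$$

Hence $p$ and $p'$ cross between $x_e$ and $x_{e'}$. Reflection in the $x$-axis exchanges $P$ and $Q$, so every statement below has a symmetric version.

A nonempty system has *type* $(k_1,k_2)$ if the degrees in $P$ are $\lessapprox k_1$, the degrees in $Q$ are $\lessapprox k_2$, and $k_1|P|+k_2|Q|\lessapprox|E|$.

Our $N$ lenses give a system of type $(k,k)$ with $N$ edges. To build it, use separate copies of each curve for its upper and lower roles, and further copies so that all degrees are at most $\lceil k\rceil$. All later systems have at most $N$ edges and $O(N)$ vertices.

A set $E'\subset E$ is *large* if $|E'|\gtrapprox|E|$. Passing to a large set preserves the type. We often do this in two ways. By Markov's inequality, we can discard objects for which some quantity exceeds $\Lambda$ times a bound on its average. If the edges at each vertex carry $\lessapprox1$ labels, we can keep the most popular label at each vertex.

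Let $W_v$ be the convex hull of the witnesses at $v$. Two vertices $v,v'$ on the same side *interfere* if they cross twice over $W_v\cap W_{v'}$. A side is *$\Delta$-flat* if each of its vertices interferes with at most $\Delta$ others.

A *dyadic interval* in a finite ordered set is a set whose ranks form a dyadic range. Any range splits into dyadic intervals, at most two of each size. We identify a dyadic interval of witnesses with its convex hull.

### Groupings

A *$(K,t,I)$-grouping that cuts $Q$* consists of:

* a large set $E'$ of edges;
* a partition of $P$ into *groups*, each incident with $\lessapprox I$ edges of $E'$;
* a partition of the edges of $E'$ at each $q\in Q$ into runs of consecutive edges, called *blocks*.

We require that there are $\lessapprox K|Q|$ blocks in total. Each block must meet $\lessapprox t$ groups and have $\lessapprox k_2/(tK)$ edges into each group.

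Throughout, $K$ is at least a fixed positive power of $N$, $t\ge1$, and

$$k_1,k_2\ge(tK)^2.\tag{3}$$

Since $|E|\gtrapprox k_1k_2$, both $tK(|P|+|Q|)$ and $K(k_1+k_2)$ are smaller than $|E|$ by a power of $N$. We call such numbers of edges *negligible*.

The *standard blocks* divide the edges at each $q$ into at most $K$ runs of $\lessapprox k_2/K$ edges. With a single group, they give a trivial $(K,1,|E|)$-grouping.

**Lemma 5 (extraction).** A $(K,t,I)$-grouping that cuts $Q$ yields a system of type $(k_1,k_2/(tK))$ with $\lessapprox I$ edges. Its $Q$-side is $\Delta$-flat, with

$$\Delta\lessapprox|Q|K^{-1-2\theta}.$$

Each new vertex inherits a subset of the edges of an old vertex. We may prescribe $K$ points on each $q$ and require that none of them separates the witnesses of a new vertex derived from $q$.

*Proof.* Apply (H) to $Q$. Subdivide the blocks at the resulting cuts and at the prescribed points. There are still $\lessapprox K|Q|$ blocks. For each block at $q$ and each group it meets, make a new copy of $q$ carrying the corresponding edges. This gives $\lessapprox tK|Q|$ new vertices, of degree $\lessapprox k_2'=k_2/(tK)$.

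If two new vertices attached to the same group interfere, their lens is uncut. That lens determines both blocks and leaves $\lessapprox t$ choices for the group. So there are $\lessapprox t|Q|^2K^{-2\theta}$ such pairs.

Discard the new vertices that belong to more than $\Lambda|Q|K^{-1-2\theta}$ of these pairs. This loses $\lessapprox|E|/\Lambda$ edges.

Each group now gives a system $(P_i,Q_i,E_i)$, and

$$\sum_i\big(k_1|P_i|+k_2'|Q_i|\big)\lessapprox\sum_i|E_i|.$$

Some nonempty one satisfies the same inequality individually. ∎

## 4. A separation lemma

Suppose each $p\in P$ has a *window*: an interval containing its witnesses, such that any two windows are equal or disjoint. Taking every window to be $\mathbb R$ is allowed. Let $\bar p$ equal $p$ on its window and $-\infty$ elsewhere.

Say that $p$ *pokes* $r\in Q$ if $\bar p>r$ somewhere. In that case, fix one such point $y(p,r)$.

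The next lemma says that if poking hardly depends on $p$, the graph breaks into small pieces. Planarity arguments for pairwise intersecting curves appear in [A+]. The use of random paths is in the spirit of [M3].

**Lemma 6.** Let $G$ be a subgraph of the system and let $\chi:Q\to\{0,1\}$. Suppose that for each vertex $p\in P$ of $G$, at most $m$ edges $p'q'$ of $G$ satisfy $\mathbf 1[p\text{ pokes }q']\ne\chi(q')$. Then $G$ has vertex-disjoint subgraphs $(V_i,E_i)$ that together contain at least a quarter of its edges and satisfy

$$|E_i|\lessapprox m+|V_i|.$$

*Proof.* Keeping at least half the edges, we may assume $\chi$ is constant. Repeatedly remove cuts of conductance less than $c/\log N$ from the current components, charging each cut to its side of smaller volume. For small $c$ this removes at most half the edges. Let $(V_i,E_i)$ be a resulting component with at least one edge.

Call an ordered pair of its edges $(e,e')=(pq,p'q')$ *bad* if one of the following holds:

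* the two edges share a vertex;
* $\mathbf 1[p\text{ pokes }q']\ne\chi$;
* $p$ pokes $q'$ and $y(p,q')\in J_e\cup J_{e'}$.

There are $O(|E_i|(m+|V_i|))$ bad pairs. For the last condition, note that for fixed $e'$ and $p$, at most one interval $J_e$ at $p$ contains $y(p,q')$. The same holds for $J_{e'}$ when $e$ and $q'$ are fixed. Call a pair *good* if it is bad in neither order.

Choose five independent uniform edges $e_1,\dots,e_5$, and a uniform endpoint $v_j$ of each. Join each two of the $v_j$ by a lazy random walk of length $\ell=O(\log^3N)$, conditioned on its endpoints. By mixing, the law of each walk is at most twice that of a stationary walk.

Let $\Pi_{jl}$ list $e_j$, the edges traversed from $v_j$ to $v_l$, and $e_l$. A given edge occurs in this list with probability $O(\ell/|E_i|)$. Lists with disjoint index pairs are independent.

Suppose $|E_i|>C\ell^2(m+|V_i|)$ for a large constant $C$. Then there is an outcome in which any two edges from lists with disjoint index pairs form a good pair. We show that this contradicts van Kampen's obstruction.

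*Case $\chi=0$.* For a good pair $(pq,p'q')$, we have

$$\bar p'\le q<\bar p\le q'\quad\text{at }x_{pq}.$$

Represent each edge $e$ by the point $(x_e,0)$. Join consecutive distinct edges of a list by a semicircle. Draw it above the axis if they share a vertex of $P$, and below if they share a vertex of $Q$. This is a drawing of $\mathsf K$.

Semicircles from lists with disjoint index pairs can meet only if they are on the same side and their endpoints interlace. Below the axis, this would make some $q-q'$ alternate at four points. Above the axis, it would force two windows to coincide and make some $p-p'$ alternate at four points. Both contradict (A). So disjoint edges of $\mathsf K$ have disjoint images, and the normalized difference of two image points is a forbidden map.

*Case $\chi=1$.* For a good pair $(e,e')=(pq,p'q')$, we have

$$q>p>q'>p'\ \text{ at }y=y(p,q'),\qquad q'>p'>q>p\ \text{ at }y'=y(p',q).$$

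So the four arcs $\{v>v'\}$, with $v\in e$ and $v'\in e'$, all contain $y$ and avoid $y'$.

Map each corner $(v,v')$ of the square $e\times e'$ to the midpoint of its arc. Extend bilinearly inside the union of the four arcs, which is a proper arc of $\mathbb T$. Along a side of the square, the interpolation takes place in the union of the two arcs of that side. Hence the maps on different squares agree.

Lift the four arcs to intervals $(a,b)\subset(y',y'+2\pi)$. The complementary arcs lift to the intervals $(b,a+2\pi)$, which have a common point. Their midpoints are shifted by exactly $\pi$. Thus exchanging $e$ and $e'$ gives the antipodal map. Composing with the walks gives a forbidden map $\widetilde{\mathsf K}\to\mathbb T$. ∎

Let $\rho\le K$ be at least a fixed positive power of $N$. A *$\rho$-net* is a set $R\subset Q$, with $|R|\le2\rho$, that has the following property. If $p,p'$ poke the same members of $R$, then only $O(|Q|\log N/\rho)$ members of $Q$ are poked by exactly one of them. A random sample of expected size $\rho$ works, by a union bound over pairs $p,p'$. The *pattern* of $p$ is the set of members of $R$ that it pokes.

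To *clean* the system, delete each edge $e=pq$ such that $J_e$ contains a point $y(p,r)$ with $r\in R$. This deletes at most $2\rho$ edges at each $p$, a negligible number in total. Afterwards:

**(B)** If $pq$ is an edge and $p$ pokes $r\in R$, then $r<q$ at $y(p,r)$.

**Corollary 7.** Suppose a $(K,t,|E|)$-grouping cuts $Q$, and all vertices in a group have the same pattern on a $\rho$-net. If each $q$ has $\lessapprox d$ edges into each group, then there is a $(K,t,d|Q|/\rho)$-grouping that cuts $Q$.

*Proof.* Apply Lemma 6 to the edges of each group. Let $\chi$ record which vertices are poked by one fixed member of the group, so that $m\lessapprox d|Q|/\rho$.

The pieces with $|V_i|>m$ have $\lessapprox|P|+tK|Q|$ edges in total, and we discard them. Use the other pieces as new groups. Pieces from the same old group are vertex-disjoint, so no block meets more groups than before. ∎

## 5. Three groupings

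In this section the system has type $(k_1,k_2)$.

**Lemma 8 (cells).** Suppose that for every edge $pq$, the vertex $p$ has $\lessapprox k_1/K$ witnesses in $W_q$. Then there is a $(K,1,|E|/K^2)$-grouping that cuts $P$.

*Proof.* Put $r=K/\Lambda$, and take the vertical decomposition given by random sampling of $P$. Discard the negligible set of edges at sampled curves.

Subdivide the cells by vertical lines, avoiding witnesses, so that each cell contains $O(|E|/r^2)$ of the points $(x_e,p(x_e))$. There are still $O(r^2)$ cells. A curve meets a cell in $O(1)$ arcs, so the curves of $P$ are divided into $O(r|P|\log N)$ arcs.

Discard an edge $pq$ if $W_q$ contains the abscissa $\xi$ of an endpoint of an arc of $p$. For fixed $p$ and $\xi$, this discards $\lessapprox k_1/K$ edges. Indeed, on each side of $\xi$, the interval $W_q$ of the farthest such edge contains the witnesses of all the others. The total loss is $\lessapprox|E|/\Lambda$.

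For each remaining edge $pq$, the curve $p$ stays in one cell over $W_q$. Any two neighbours of $q$ cross over $W_q$, by (2). So this cell depends only on $q$. Group $Q$ by cells. As blocks, use the arcs of $P$, subdivided to carry at most $k_1/K$ edges each. ∎

**Lemma 9 (chains).** Suppose $\rho$ is at least a fixed positive power of $N$, and $K\ge\rho^3$. Then there is a $(K,\rho,|E|/\rho^2)$-grouping that cuts $Q$.

*Proof.* Use the standard blocks and the window $\mathbb R$. Choose a $\rho$-net $R$ and clean the system.

Fix $q\in Q$ and $r,r'\in R$. Say that an edge $pq$ has *kind* $r$ if $p$ pokes $r$ but not $r'$, and kind $r'$ in the opposite case. We claim that only $O(1)$ blocks at $q$ contain both kinds.

The crossings of $q$ with $r$ and $r'$ divide $\mathbb R$ into at most five intervals. Let $X$ be one of them. If $r<q$ on $X$, then $p$ pokes $r$ for every edge $pq$ with witness in $X$. So only one kind occurs there. The same applies to $r'$.

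Assume therefore that $r,r'\ge q$ on $X$. Suppose four edges $p_iq$, with witnesses $x_1<\dots<x_4$ in $X$, alternate in kind. Let $y_i$ be the chosen point where $p_i$ pokes $r$ or $r'$. By (B), $y_i\notin X$.

The difference $p_i-p_{i+1}$ is positive at $x_i,y_i$ and negative at $x_{i+1},y_{i+1}$. Traverse $\mathbb T\setminus X$ starting at the right end of $X$. By (A), we meet the points in the order $y_4,y_3,y_2,y_1$. But $r<r'$ at $y_i$ when $p_iq$ has kind $r$, and $r'<r$ at $y_i$ otherwise. This contradicts (A) and proves the claim.

Discard the $O(\rho^2)$ blocks at each $q$ that contain both kinds for some $r,r'$. This loses $\lessapprox|E|/\rho$ edges. In each remaining block the patterns form a chain under inclusion, so there are at most $2\rho+1$ of them.

Group $P$ by pattern. After dyadic pigeonholing, each nonempty pair (block, group) carries between $u$ and $2u$ edges, for some $u$. The number of such pairs is at most

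$$\min\{|E|/u,\ (2\rho+1)K|Q|\}.$$

Refine the groups by colouring $P$ randomly with $\lceil u\rho K/k_2\rceil$ colours. There are now $\lessapprox\rho K|Q|$ nonempty pairs. By Chernoff's bound, each carries $\lessapprox k_2/(\rho K)$ edges. Discard the blocks that meet more than $\Lambda\rho$ groups.

We have a $(K,\rho,|E|)$-grouping. Each $q$ has at most $K$ blocks, and hence $\lessapprox k_2/\rho$ edges into each group. Apply Corollary 7. ∎

**Lemma 10 (flat families).** If $P$ is $\Delta$-flat, there is a $(K,1,\Delta k_1+|E|/K^2)$-grouping that cuts $Q$.

*Proof.* Use the standard blocks throughout.

**Step 1: aligning windows.** Split the witnesses in each $W_p$ into dyadic intervals. Keep the most popular size, and then the more popular interval of that size at each $p$. A large set of edges remains. Each $p$ now has a window inside its original $W_p$, and any two windows are equal or disjoint. Flatness will always refer to the original intervals $W_p$.

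Let $e=pq$ and $e'=p'q$ lie in different blocks, with $p,p'$ having the same window $[a,b]$. Say that $e'$ *dominates* $e$ if $p<p'$ at both $a$ and $b$.

If at least half the edges are undominated, keep those and go to Step 3. Otherwise go to Step 2.

**Step 2: dominated edges.** Suppose an edge is dominated by a later edge. Its window $[a,b]$ is then the window of the last edge of its block. Among the edges at $q$ in later blocks with this window, choose $p^*q$ with $p^*(a)$ largest.

By (2) and (A), this one edge dominates every edge of the block that is dominated by a later edge. Argue symmetrically for earlier edges. Thus each block has at most two *sentinels* $p^*$, which account for all its dominated edges.

For each window $[a,b]$, rank its curves by their values at $a$ and at $b$. A *box* is the set of curves whose two ranks lie in two given dyadic intervals. Each curve lies in $O(\log^2N)$ boxes. The curves that are below a sentinel at both $a$ and $b$ form a union of $O(\log^2N)$ boxes.

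Assign each dominated edge $e=pq$ to such a box $B\ni p$, belonging to its sentinel $p^*$. Then each block uses $O(\log^2N)$ boxes. Any $\tilde p\in B$ with $\tilde p(x_e)\ge p(x_e)$ is above $p^*$ at $x_e$, and so interferes with $p^*$. Hence there are at most $\Delta$ such curves. In particular, $\Delta\ge1$.

For each box $B$, sample its curves with probability $1/(2\Delta)$. Divide $\mathbb R$ into the intervals $U$ corresponding to the pieces of the upper envelope of the sample. If the sample is empty, use one interval and the envelope $-\infty$.

Keep an edge $e=pq$ assigned to $B$ if $p$ is strictly above this envelope at $x_e$. Label it $(B,U)$, where $x_e\in U$. We have three estimates.

* Each dominated edge is kept with probability at least $1/2$.
* With high probability, each label is used by $O(\Delta\log N)$ vertices $p$. Indeed, consider the curves of $B$ that rise above the envelope at a witness in $U$. This set contains no sampled curve. It is determined by $B$, one curve (or $-\infty$) and a range of witnesses, so a union bound applies.
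* The expected number of envelope pieces for $B$ is $O(1+|B|/\Delta)$. If $|B|<\Delta$, the expected number of pairs (vertex, label) for $B$ is therefore $O(|B|)$. Otherwise it is $O(|B|\log N)$. The expected total is $\lessapprox|P|$.

Fix an outcome with a large set of kept edges that satisfies the last two bounds. After passing to a large subset, each $p$ has a single label $(B,U)$. Group $P$ by labels. Each group has $\lessapprox\Delta k_1$ edges.

Intersect the window of each $p$ with its interval $U$, and repeat the alignment of Step 1. Redefine domination using the new windows and the remaining edges. If at least half these edges are undominated, keep those and go to Step 3.

Otherwise keep the dominated edges. Those in a given block use at most two new windows, namely the windows of the block's first and last edges. They also use only $O(\log^2N)$ boxes. A box and a new window determine the label, because the window lies inside $U$. So each block meets $\lessapprox1$ groups, and we have a $(K,1,\Delta k_1)$-grouping.

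**Step 3: undominated edges.** Let $e=pq$ and $e'=p'q$ lie in different blocks, with $x_e<x_{e'}$. Then

$$\bar p\ge\bar p'\ \text{ on }(-\infty,x_e],\qquad \bar p\le\bar p'\ \text{ on }[x_{e'},\infty).\tag{4}$$

This is immediate if the windows differ. If they coincide, a violation together with (2) would give two crossings in the window, and one edge would dominate the other.

Choose a $\rho$-net $R$ with $\rho=K/\Lambda$, and clean the system. Fix $q$ and $r\in R$. The set $\{r<q\}$ has at most two components $V$ in $\mathbb R$. Say that the edge $pq$ *sees* $V$ if $\bar p>r$ somewhere in $V$. By (B), $p$ pokes $r$ exactly when $pq$ sees one of these components.

Suppose $e_1<e_2<e_3$ lie in three different blocks at $q$, and $e_1,e_3$ see $V$. Then $e_2$ sees $V$ too. This is clear if $x_{e_2}\in V$. If $V$ lies to the right of $x_{e_2}$, apply (4) to $e_1,e_2$. If it lies to the left, apply (4) to $e_2,e_3$.

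So seeing $V$ is constant on all but two blocks at $q$. The pattern is therefore constant on all but $4|R|$ blocks at $q$. Discard the exceptional blocks, losing $\lessapprox|E|/\Lambda$ edges.

Order $P$ by windows from left to right, and within a window $[a,b]$ by decreasing $p(a)$. By (4), different blocks at the same $q$ occupy disjoint ranges in this order. Split each such range into dyadic intervals. Keep only the edges belonging to intervals of the most popular size.

Group $P$ by pattern and by dyadic interval of this size. Each block meets at most two groups, and each group meets at most one block at any $q$. Corollary 7 with $d=k_2/K$ gives a $(K,1,|E|/K^2)$-grouping. ∎

## 6. Proof of Theorem 1

Fix a small $\delta>0$ and put $\rho=k^\delta$.

**Proposition 11.** There are $c,C>0$, depending only on $\theta$, with the following property. A system of type $(k_1,k_2)$ with $k_1,k_2\ge\rho^C$ yields a system of type $(k_1/A,k_2/B)$, where $\rho\le A\le B\le\rho^C$, with

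$$\lessapprox|E|\,(AB)^{-1-\theta-c}$$

edges.

*Proof.* Call the given system the *base*. Every vertex of a derived system descends from a base vertex. Its *span* is the number of witnesses of that base vertex in its own interval $W_v$. Initially the spans on the two sides are $\lessapprox k_1$ and $\lessapprox k_2$.

We track a number $I$, initially $|E|$, such that the current system has $\lessapprox I$ edges. A side with degree parameter $d$ has *reserve* $\Phi$ if it is $\Delta$-flat with $\Delta d\lessapprox I/\Phi^2$.

The trivial grouping and Lemmas 8–10, each followed by Lemma 5, give four operations. Each cuts one side and leaves the degree parameter of the other unchanged.

| Operation | Requirement | Degree of cut side divided by | $I$ divided by | New reserve of cut side |
|---|---|---|---|---|
| Cut$(K)$ | none | $K$ | $1$ | $K^{1+\theta}$ |
| Cell$(K)$ | hypothesis of Lemma 8 | $K$ | $K^2$ | $K^\theta$ |
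| Chain$(K)$ | $K\ge\rho^3$ | $\rho K$ | $\rho^2$ | not used |
| Flat$(K)$ | other side has reserve $K$ | $K$ | $K^2$ | $K^\theta$ |

To check the last column, note that for $t=1$ Lemma 5 gives $\Delta\cdot(d/K)\lessapprox IK^{-2-2\theta}$, in terms of the old $d$ and $I$. Using the prescribed points in Lemma 5, each operation also divides the span bound of the cut side by $K$.

Choose a fixed $M$ with $6\theta^{M+1}\le(1-\theta)/4$, and set

$$\mu=\rho^{(1-\theta)/4},\qquad K_i=\rho^{3\theta^i},\qquad H_i=K_0K_1\cdots K_i\quad(0\le i\le M).$$

Put $C_0=2+3/(1-\theta)$. Below, every product $tK$ is at most $\rho^{C_0}$, and so is the total factor by which either degree is divided. Thus $C=3C_0$ ensures (3).

For each base edge $e=pq$ and each $i$, define two dyadic intervals of base witnesses containing $x_e$:

* $D_i^P(e)$ is the largest one containing at most $k_1/H_i$ witnesses of $p$;
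* $D_i^Q(e)$ is the largest one containing at most $k_2/(\mu H_i)$ witnesses of $q$.

One of these two intervals contains the other. We will use the following observation and its analogue for $P$.

**(C)** If the current $Q$-vertices have span $\lessapprox s=k_2/(\mu H_i)$, we can pass to a large set of edges on which $W_q\subset D_i^Q(e)$ for every edge $e$ at $q$.

Indeed, unless $D_i^Q(e)$ is the whole range, its dyadic parent contains more than $s$ witnesses of the base vertex. Only $\lessapprox1$ such parents of each size meet a run of $\lessapprox s$ witnesses. So the edges at a current vertex use $\lessapprox1$ intervals $D_i^Q(e)$, and we keep the most popular one.

**Case 1: at least half the base edges satisfy $D_i^Q(e)\subset D_i^P(e)$ for every $i$.** Keep these edges, and perform the following operations.

1. Apply Chain$(\mu K_0)$ cutting $Q$, then Cell$(K_0)$ cutting $P$.
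2. For $i=1,\dots,M$, apply Flat$(K_i)$ cutting $Q$, then Cell$(K_i)$ cutting $P$.

Flat$(K_i)$ is allowed because the preceding operation gives $P$ the reserve $K_{i-1}^\theta=K_i$.

Just before Cell$(K_i)$, the $Q$-spans are $\lessapprox k_2/(\mu H_i)$, and the degree parameter of $P$ is $k_1K_i/H_i$. By (C), we may assume that $W_q\subset D_i^Q(e)\subset D_i^P(e)$ for each edge $e=pq$. So $p$ has at most $k_1/H_i$ witnesses in $W_q$, as Lemma 8 requires.

The degrees are divided by $A=H_M$ and $B=\rho\mu H_M$. The number $I$ is divided by $G=\rho^2H_M^4K_0^{-2}$. Since $H_M^{1-\theta}=K_0^{1-\theta^{M+1}}$,

$$\frac{G}{(AB)^{1+\theta}}=\rho^{1-\theta}\mu^{-1-\theta}\rho^{-6\theta^{M+1}}\ge\rho^{(1-\theta)/4}.$$

**Case 2: otherwise.** For some $i$, a large set of base edges satisfies $D_i^P(e)\subset D_i^Q(e)$. Keep these edges, write $H=H_i$, and set

$$L_0=H^{1-\theta},\qquad L_j=H^{(1-\theta^2)\theta^{j-1}}\quad(j\ge1).$$

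Apply Cut$(L_0)$ to $Q$. Then apply Flat$(L_1)$, Flat$(L_2)$, and so on, cutting $P$ and $Q$ alternately. These operations are allowed because $L_1=L_0^{1+\theta}$ and $L_{j+1}=L_j^\theta$ for $j\ge1$. The infinite products are

$$L_1L_3L_5\cdots=H,\qquad L_0L_2L_4\cdots=H,\qquad\prod_{j\ge1}L_j^2=H^{2+2\theta}.$$

So after a number of steps depending only on $\theta$, the number $I$ has been divided by at least $H^{2+2\theta}\mu^{-(1-\theta)/2}$. Stop there. Apply Cut once to each side, so that both degrees and both span bounds have been divided by exactly $H$.

By the analogue of (C), we may assume that $W_p\subset D_i^P(e)\subset D_i^Q(e)$ for each edge $e=pq$. Then $q$ has at most $k_2/(\mu H)$ witnesses in $W_p$. So we can apply Cell$(\mu)$, cutting $Q$.

Now $A=H$ and $B=\mu H$. The total factor $G$ dividing $I$ satisfies

$$\frac{G}{(AB)^{1+\theta}}\ge\mu^{(1-\theta)/2}.$$

In both cases $G\ge(AB)^{1+\theta}\rho^{(1-\theta)^2/8}$ and $AB\le\rho^{2C}$. Take $c=(1-\theta)^2/(16C)$. ∎

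Start with the system of type $(k,k)$ that has $N$ edges. While both degree parameters are at least $\rho^C$, apply Proposition 11 or its symmetric version, so that the larger parameter is divided by $B$.

The ratio of the two parameters stays at most $\rho^C$. The process stops after at most $1/\delta$ rounds, with $k_1k_2\le\rho^{3C}$. The final system has at least one edge, so

$$N\gtrapprox\big(k^2\rho^{-3C}\big)^{1+\theta+c}=k^{(2-3C\delta)(1+\theta+c)}.$$

For sufficiently small $\delta$, this contradicts (1). Hence $\nu(n)=O_\varepsilon(n^{4/3+\varepsilon})$. Lemma 4 with $w=1/2$ gives the cutting bound. ∎

## 7. Circles and incidences

**Proof of Theorem 2.** Rotate the plane so that no circle has a vertical tangent at a point where it meets another circle. Each upper or lower semicircle is a graph with

$$f'(x)=h(b+cx),\qquad h(s)=\frac{s}{\sqrt{1-s^2}},$$

where $c$ is its signed curvature.

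Choose $s_0<1$ so that $|b+cx|<s_0$ at all meeting points. Redefine $h$ outside $[-s_0,s_0]$ to make it continuous and strictly increasing on $\mathbb R$. This extends the middle parts of the semicircles to $2n$ graphs over $\mathbb R$.

The derivative of the difference of two of these functions has the sign of a linear function. So the difference is a nonzero constant, strictly monotone, or strictly unimodal. The graphs are therefore pseudo-parabolas. Apply Theorem 1, and also cut each circle at the ends of its two middle parts. This proves the cutting bound.

At each point of tangency, choose one tangent pair. Its two graphs have different values of $c$, and the graph with smaller $c$ lies below the other. Lower every graph by $\eta c$, where $\eta>0$ is small. Each chosen tangency becomes an arbitrarily short lens, and these lenses do not overlap. So there are at most $\nu(2n)$ points of tangency. ∎

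**Proof of Theorem 3.** We follow [Sz] and [AS]. Cut the curves into pseudo-segments, and join consecutive points along each arc. This draws a simple graph with $m$ vertices and $O(n^2)$ crossings. If there are $\mathcal I$ incidences, the graph has at least $\mathcal I-O(n^{4/3+\varepsilon})$ edges. The crossing lemma gives

$$\mathcal I=O_\varepsilon(m^{2/3}n^{2/3}+m+n^{4/3+\varepsilon}).\tag{5}$$

This proves the claim for pseudo-parabolas. It also proves the claim for circles and parabolas when $m>n/2$.

If $m<2n^{1/3}$, we use the fact that three points lie on at most one curve. The Kővári–Sós–Turán theorem gives $\mathcal I=O(mn^{2/3}+n)=O(n)$.

In the remaining range, represent the circles $x^2+y^2=ax+by+c$, or the parabolas, by their coefficient points in $\mathbb R^3$. The curves through a given point form a plane. Put

$$s=\lceil m^{3/2}n^{-1/2}\rceil,\qquad r=n/s\asymp(n/m)^{3/2}.$$

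Matoušek's partition theorem [M1] divides the coefficient points into at most $r$ classes, of sizes between $s$ and $2s$. Each class lies in a relatively open simplex, and each plane meets without containing only $O(r^{2/3})$ of these simplices.

At most two of our planes contain a given simplex, because two curves share at most two points. Such containments contribute $O(n)$ incidences.

Let $m_i$ be the number of other planes meeting the $i$th simplex. Then $\sum_i m_i=O(mr^{2/3})$. Apply (5) to each class and use Hölder's inequality:

$$\mathcal I=O_\varepsilon\big(m^{2/3}n^{2/3}r^{1/9}+mr^{2/3}+n^{4/3+\varepsilon}r^{-1/3}+n\big)=O_\varepsilon\big(m^{1/2}n^{5/6+\varepsilon}+n\big).\qquad∎$$
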